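\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}.\ }
\begin{document}

\begin{center}{\bf On Totally Nonnegative Matrices and the Computation of\\
Planar Ising and Spanning Tree Partition Functions}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Nested dissection evaluates the Ising partition function of a planar graph on $n$
vertices, or counts its spanning trees, in $O(n^{\omega/2})$ operations, where
$\omega$ is the exponent of matrix multiplication. We compute both quantities
deterministically, with relative error $\eps$, in time
$n^{1+o(1)}\log^{O(1)}(1/\eps)$. The couplings may be any ferromagnetic ones. The
main step is to show that every totally nonnegative matrix can be applied to a
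vector, to high accuracy, in nearly linear time. This comes from the bound of a
determinant by a trace which Widom used for random Young tableaux.
\end{abstract}

By the theorems of Kirchhoff, Kasteleyn \cite{Ka} and Fisher \cite{Fi}, the sums
\[T=\sum_{\rm spanning\ trees}\ \prod_{e\ \rm in\ the\ tree}c_e,\qquad
Z=\sum_{\sigma\in\{\pm1\}^n}\exp\sum_{e=uv}J_e\,\sigma_u\sigma_v\]
attached to a planar graph with $n$ vertices are given by sparse determinants. In
1979 Lipton, Rose and Tarjan \cite{LRT} showed how to evaluate such determinants in
$O(n^{3/2})$ arithmetic operations, or $O(n^{\omega/2})$ with fast matrix
multiplication (see also \cite{AY}). The Ising algorithms of \cite{GLV,LC} also
have exponent $3/2$. Linear systems in a planar Laplacian are now solved in linear
time \cite{KM}, and the question is whether the determinants can be had almost as
quickly.

To our knowledge $n^{\omega/2}$ has remained the best bound at high accuracy. There
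are randomized approximations on general graphs, for $Z$ in \cite{JS} and for $T$
in \cite{DPPR,Chu,LPY}. Their cost grows like a power of $1/\eps$, and the last of
them takes about $n^{3/2}/\eps$ steps on a planar graph. Hierarchical matrices
\cite{H,BH} and the method of \cite{SSO} reach high accuracy in nearly linear time,
but the guarantees there are for discretized elliptic operators and depend on the
ellipticity constants.

We shall show that if $W^{-1}\le c_e\le W$ and $0\le J_e\le W$, then $\log T$ and
$\log Z$ can be computed to within $\eps$ in
\begin{equation}n\,2^{O(\sqrt{\log n})}\,\log^{O(1)}(W/\eps)\label{time}\end{equation}
bit operations, on every planar graph. The plan is modelled on the shortest path
algorithm of Fakcharoenphol and Rao \cite{FR}. They cut the graph into pieces and
use the Monge property of the distances between boundary points. For us the
corresponding matrices are {\it totally nonnegative}, meaning that all their minors
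are nonnegative, by theorems of Fomin \cite{Fo} and Lis \cite{Li}. What has been
missing is a way to turn this property into speed.

We get one from the inequality with which Widom \cite{W} replaced a
Riemann--Hilbert analysis in the proof of convergence of moments for random Young
tableaux.

\head{Lemma 1} (\cite{W}) A matrix $K$ with spectrum in $(-\infty,1]$ satisfies
$\det(I-K)\le e^{-\tr K}$.

\head{Proof} The determinant is a product of nonnegative factors $1-\lambda$, each
at most $e^{-\lambda}$.\medskip

We begin with totally nonnegative matrices. Each entry of a suitable resolvent will
be bounded by a determinant, and the trace which then appears is controlled by the
other entries of the same resolvent. Norms are operator norms, and $A[I,J]$ is the
submatrix with rows $I$ and columns $J$.

\head{Lemma 2} Let $A$ be totally nonnegative, and either finite or bounded on
$\ell^2(\mathbb Z)$. Put $B=A(I+A^TA)^{-1}$. Then $|B(i,j)|\le e^{-2Q(i,j)}$, where
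\begin{equation}Q(i,j)=\sum_{x<i,\ y\ge j}B(x,y)^2+\sum_{x\ge i,\ y<j}B(x,y)^2.
\label{Q}\end{equation}

\head{Proof} Suppose $A$ is finite, with $m$ rows. Following Postnikov \cite{P},
let $C$ have as its columns first the vectors $(-1)^{x+1}e_x$ for $x=m,\dots,1$ and
then the columns of $A$. Expansion along the first columns shows that every maximal
minor $\Delta_S$ of $C$ is a minor of $A$, so $\Delta_S\ge0$. Let
$\Pi=C^T(CC^T)^{-1}C$, an orthogonal projection. Its indices correspond to the rows
and columns of $A$. Since $CC^T=I+AA^T$, its entry for row $x$ and column $y$ is
$\pm B(x,y)$.

Let $u$ and $v$ be the indices of row $i$ and column $j$, and $J$ the set of indices
strictly between them. Thus $J$ consists of the rows $x<i$ and the columns $y<j$. If
$p_k\in[0,1]$ are the eigenvalues of $\Pi[J,J]$, then $\Pi^2=\Pi$ gives
\begin{equation}\sum_kp_k(1-p_k)=\sum_{a\in J,\ b\notin J}\Pi(a,b)^2\ge Q(i,j).
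\label{trace}\end{equation}

For any square matrix $H$ we have $\det(CHC^T)/\det(CC^T)=\det(I+(H-I)\Pi)$. Take
$H=D+t\,e_ue_v^T$ with $D$ diagonal, expand the left side by the Cauchy--Binet
formula, and compare coefficients of $t$. When $D=I$ we get
\[\Pi(u,v)=\frac1{\det CC^T}\sum_{S\not\ni u,v}(-1)^{|S\cap J|}\,
\Delta_{S\cup u}\,\Delta_{S\cup v}.\]
When $D$ is $-1$ on $J$ and $1$ elsewhere the signs disappear, and we
get\footnote{This is the determinant for the density matrix of impenetrable bosons,
as in Lenard \cite{Le}.}
\[\frac1{\det CC^T}\sum_{S\not\ni u,v}\Delta_{S\cup u}\,\Delta_{S\cup v}
=\frac12\,\Big|\det\,(I-2\Pi)[J\cup v,J\cup u]\Big|.\]
All terms on the left are nonnegative, so this is an upper bound for $|B(i,j)|$.

The last matrix is a contraction, because $I-2\Pi$ is orthogonal. It is
$I-2\Pi[J,J]$ with one row and one column added. By interlacing of singular values
its determinant is at most, in absolute value, the product of the $|1-2p_k|$ with
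the smallest omitted. Apply Lemma~1 to the diagonal matrix of the remaining numbers
$4p_k(1-p_k)$. By (\ref{trace}) its trace is at least $4Q(i,j)-1$. Hence
$|B(i,j)|\le\frac12e^{1/2}e^{-2Q(i,j)}$, which is enough.

In the infinite case the finite sections of $A$ and $A^T$ converge strongly. So the
corresponding $B$ converge entrywise, and Fatou's lemma completes the proof.\medskip

The pieces of our graph will have holes, so we need matrices which come from a
cylinder (compare \cite{LP}). Let $\hat A$ be a totally nonnegative matrix on
$\mathbb Z\times\mathbb Z$ with summable rows and $\hat A(i+m,j+m)=\hat A(i,j)$.
Its symbol is
\[A_\theta(i,j)=\sum_k\hat A(i,j+km)\,e^{\sqrt{-1}\,k\theta},\qquad1\le i,j\le m.\]
We call $A$ {\it cylindric with bound} $U\ge m$ if $A=A_{\theta_0}$ for such a
symbol, where $\theta_0$ is $0$ or $\pi$, and
\[\|A\|\le U,\qquad\|A_\theta-A\|\le U|\theta-\theta_0|\quad{\rm for}\quad
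|\theta-\theta_0|\le1/U.\]
A finite totally nonnegative matrix of norm at most $U$ is an example, with $\hat A$
block diagonal. Rectangular matrices are included by adding zero rows or columns.
Below $0<\delta<1/4$ and $L=\log(U/\delta)$.

\head{Lemma 3} Let $A$ be cylindric with bound $U$. Partition its rows and its
columns into intervals, $b$ in all. Then all but $O(bL^2)$ of the resulting blocks
are within $\delta$ of a matrix of rank $O(L^4)$.

\head{Proof} Let $q$ be an odd integer near $C_0L$, where $C_0$ is a large absolute
constant. For $\tau>0$ set
\[B=\tau A(\tau^2+A^TA)^{-1},\qquad\Phi_\tau=(4BB^T)^{(q-1)/2}\,2B.\]
Thus $\Phi_\tau$ comes from $A$ by replacing each singular value $s$ by
$\sech^q\log(\tau/s)$.

We first recover $A$ from the $\Phi_\tau$. Let $f(u)=e^u\sech^qu$ and
$\alpha=\int f\ge1/(2q)$. Since $|\cosh(u\pm i\pi/4)|\ge2^{-1/2}\cosh u$, shifting
the contour gives $|\hat f(\xi)|\le\alpha\,2^{q/2}e^{-\pi|\xi|/4}$. By Poisson
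summation $\sum_lf(l/q-\log s)=\alpha q\,(1+O(e^{-q}))$, uniformly in $s$. Therefore
\[A=\frac1{\alpha q}\sum_{\tau=e^{l/q},\ l\in\mathbb Z}\tau\,\Phi_\tau+O(Ue^{-q}).\]
The terms with $\tau>4U$ contribute $O(U2^{-q})$, and those with $\tau<\delta/(20q)$
at most $\delta/5$. There remain $O(L^2)$ terms, with coefficients at most $8U$. It
suffices to show for each of them that all but $O(b)$ blocks of $\Phi_\tau$ are
within $O(2^{-q})$ of rank $O(q^2)$. We may assume $\|B\|>1/4$, for otherwise
$\|\Phi_\tau\|\le2^{-q}$.

Let $\hat B=\tau\hat A(\tau^2+\hat A^T\hat A)^{-1}$. Its symbol is
$B_\theta=\tau A_\theta(\tau^2+A_\theta^*A_\theta)^{-1}$. Let $r_i\le1/4$ be the
squared norm of row $i$ of $\hat B$. Then $M=r_1+\dots+r_m$ is the mean over
$\theta$ of the squared Hilbert--Schmidt norm of $B_\theta$. Now $B_\theta$ is a
block of $\frac\tau2((H+i\tau)^{-1}+(H-i\tau)^{-1})$, where $H$ is the Hermitian
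matrix with off-diagonal blocks $A_\theta$ and $A_\theta^*$. So
$\|B_\theta-B\|\le\|A_\theta-A\|/\tau$, and $\|B_\theta\|\ge1/8$ when
$|\theta-\theta_0|\le\min(1,\tau)/(8U)$. With $C_0$ large we therefore have
$M\ge e^{-q/4}$, and also $m\le e^{q/4}$.

Apply Lemma~2 to $\hat A/\tau$. The two sums in (\ref{Q}) are finite at a nonzero
entry of $\hat B$, and hence everywhere. Their difference has the form
$\rho_i-\kappa_j$, where $\rho_{i+1}-\rho_i=r_i$ and $\kappa_{j+1}-\kappa_j$ is the
squared norm of column $j$. Both sequences increase by $M$ over a period, and
\begin{equation}|\hat B(i,j)|\le e^{-2|\rho_i-\kappa_j|}.\label{band}\end{equation}

In $B(i,j)=\sum_k\pm\hat B(i,j+km)$ keep only the terms with
$|\rho_i-\kappa_{j+km}|\le q$, and call the result $B'$. By (\ref{band}),
\[\|B-B'\|\le2me^{-2q}/(1-e^{-2M})\le e^{-q}.\]
So if $\Phi'$ is formed from $B'$ as $\Phi_\tau$ was from $B$, then
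$\|\Phi_\tau-\Phi'\|=O(2^{-q})$.

Place row $i$ at $\rho_i$ and column $j$ at $\kappa_j$ on the circle
$\mathbb R/M\mathbb Z$. Then $B'$ connects only points within distance $q$, and
$\Phi'$ only points within $q^2$. An entry of $B'$ has at most $2q/M+1$ terms. So
the rows of $B'$ lying in an arc of length $\ell$ have total squared norm at most
\begin{equation}(2q/M+1)\min(M,\ell+1)\le2q+\ell+1.\label{mass}\end{equation}
The same holds for columns.

Call an interval of rows or columns short if the values of $\rho$ or $\kappa$ on it
vary by at most $q^2$. If $I$ is a short interval of rows, the rows $I$ of $\Phi'$
are unchanged when we set to zero all rows of $B'$ outside a certain arc of length
at most $3q^2$. By (\ref{mass}), what is left of $2B'$ has only $O(q^2)$ singular
values above $1/2$. The others become at most $2^{-q}$ in the $q$th power. So every
block with rows $I$ is as required, and likewise every block with a short interval
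of columns.

The long intervals of rows occupy arcs of length more than $q^2$ with disjoint
interiors. So any point is within $q^2$ of at most four of them, and the same is
true for columns. A block of $\Phi'$ vanishes unless an endpoint of one of its two
arcs is within $q^2$ of the other arc. Hence at most $8b$ blocks with two long
intervals are nonzero, and the lemma follows.\medskip

Here is the first of our two results. The data structure is Hackbusch's \cite{H}.

\head{Proposition 1} Let $A$ be an $m\times m$ totally nonnegative matrix of norm at
most $U$, where $U\ge m$, or more generally a cylindric matrix with bound $U$.
Suppose we are given $A'$ with $\|A'-A\|\le\delta$. In $O(m^2L^6)$ operations we can
find a matrix within $5m\delta$ of $A$, in a form which can be applied to any vector
in $O(mL^8)$ operations.

\head{Proof} Run Gaussian elimination with complete pivoting on $A'$ until all
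remaining entries are at most $4\delta$ in absolute value. If this takes at most
$CL^5$ steps, keep the rank one matrices that were subtracted and discard the
remainder. If not, halve the rows and the columns and treat the four blocks of $A'$
in the same way. Every entry is changed by at most $4\delta$.

Suppose a block of $A$ is within $\delta$ of rank $r$, and that the elimination on
it lasts $k\ge r$ steps. The product of the pivots is a $k\times k$ minor of the
block of $A'$. Bounding it by the $k$ largest singular values gives
\[(4\delta)^k\le(2U)^r(2\delta)^{k-r},\]
and so $k\le r\log_2(U/\delta)$. By Lemma~3, if $C$ is large then only $O(2^dL^2)$
blocks are divided at depth $d$. The blocks kept at that depth have side
$O(m2^{-d})$ and rank $O(L^5)$, so together they cost $O(mL^7)$ to apply. The
eliminations at one depth cost $O(m^2L^5)$, and there are $O(L)$ depths.\medskip

The conclusion of Lemma~3, and with it the proposition, is unaffected if rows and
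columns are multiplied by signs or if the order of the columns is reversed.

Next we take up the planar problems. The graph may be assumed simple and connected.
Replacing each vertex by a tree of new edges, which we call {\it rigid}, we make all
degrees at most three. We draw the graph on the sphere. All curves below avoid the
vertices and cross the edges transversally.

The following dissection is a version of those in \cite{FR,KMS}. It rests on
Miller's theorem \cite{Mi}: in a plane triangulation with $N$ vertices carrying
nonnegative weights, one can find in linear time a simple cycle of length
$O(\sqrt N)$ with at most $2/3$ of the weight strictly on either side.

\head{Lemma 4} In time $O(n\log n)$ one can construct a binary tree of $O(n)$
regions, of depth $O(\log n)$, whose root is the sphere. Each region is bounded by
$O(1)$ disjoint simple closed curves. Unless it is a leaf, it is cut into its
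children by a {\it seam}, which is a closed curve or $O(1)$ disjoint arcs. Suppose a
region contains $v$ vertices, and has $t$ crossings on its boundary and $s$ on its
seam. Then $v+t=O(\log^2n)$ at the leaves, and the sum of $v+(t+s)^2$ over all
regions is $O(n\log n)$.

\head{Proof} We stop when $N=v+t\le C\log^2n$. Otherwise collapse each of the $h$
holes of the region to a vertex, and put a marker vertex on each of the $t$
half-edges ending there. Subdivide and add edges to get a triangulation. Apply
Miller's theorem, with the weight on the original vertices, the markers or the holes
according to the depth modulo three. Push the cycle slightly to one side, except at
the holes. Since the degrees are at most three, this gives a seam with
$s=O(\sqrt N)$.

The cycle visits each hole at most once. So each child has one new hole, together
with the old ones strictly on its side. Over three levels $h$ becomes at most
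$2h/3+3$, and so it stays bounded. Over the same three levels $v$ and $t$ become at
most $2v/3+O(\sqrt N)$ and $2t/3+O(\sqrt N)$, so the depth is $O(\log n)$. One cut
multiplies the total of $N$ by at most $1+O(1/\log n)$, so this total is $O(n)$ on
every level.

Finally let $t_i$ be the values of $t$ three levels below a region. Then
$\sum t_i\le t+O(\sqrt N)$, and so
\[\sum t_i^2\le\max t_i\,\sum t_i\le\tfrac34t^2+O(N).\]
Hence the total of $t^2$ is also $O(n)$ on every level.\medskip

Subdivide the edges so that every crossing lies on an edge of its own, no two of
these {\it crossed edges} having a common endpoint. One part of a subdivided edge
keeps its weight and the others are rigid. The graph still has $O(n)$ vertices. The
rigid edges form a forest, whose contraction gives back the original graph. We now
define a matrix $K$ for each problem.

For $T$, give the rigid edges a large conductance $\Lambda$. Let $K$ be the
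Laplacian with 1 added to one diagonal entry, so that $\det K$ is the sum over
spanning trees. A rigid edge lies in a cut with no other rigid edge, so it is absent
from the random spanning tree with probability $O(nW/\Lambda)$. Hence $\det K$,
divided by a factor $\Lambda$ for each rigid edge, is $T(1+O(n^2W/\Lambda))$. We
take $\Lambda=Cn^2W/\eps$.

For $Z$, put $x_e=\tanh J_e$, and $x_e=1$ on rigid edges. Then
$Z=2^nE\prod\cosh J_e$, where $E$ is the sum of $\prod x_e$ over the subgraphs with
all degrees even. The sum over the subgraphs which are odd just at $a$ and $b$ is
$E\,\langle\sigma_a\sigma_b\rangle$. In particular
$0\le\partial\log E/\partial x_e\le1$. So we may move all $x_e$ into
$[\eps/(Cn),1-\eps/(Cn)]$.

Now replace each vertex by a {\it cell}, a triangle with a pendant vertex at each
corner, all six edges having weight 1. An edge $e$ of the graph joins pendant
vertices of two cells and has weight $x_e$. The perfect matchings then correspond to
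the even subgraphs. Orient the edges, in linear time, so that every bounded face has
an odd number of clockwise edges. Let $K$ be the skew-symmetric weighted adjacency
matrix. By Kasteleyn's theorem all terms of its Pfaffian have the same sign, so
$\det K=E^2$. A cell has no even cycle, so the matching inside it is determined by
the edges leaving it, even after vertices are removed. Therefore
\begin{equation}|K^{-1}(p,p')|\le\langle\sigma_a\sigma_b\rangle\le1\qquad
\hbox{for $p,p'$ in the cells of $a,b$.}\label{corr}\end{equation}

In both problems we call the two indices of $K$ at the ends of a crossed edge its
{\it ports}. For a set $S$ of crossed edges, $X_S$ denotes the off-diagonal entries
of $K$ on these edges. As a matrix on the ports of $S$ it is a direct sum of
invertible $2\times2$ blocks. Let $K_F$ be $K$ with these entries deleted for all
crossed edges not in $F$, and put $G_F=K_F^{-1}$. The norms of $K_F$, $G_F$ and
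$X_S^{\pm1}$ are at most
\[U=(nW/\eps)^{O(1)}.\]
For $G_F$ this follows in the Ising case from (\ref{corr}), with some $x_e$ equal to
zero. In the tree case the expansion in walks gives $0\le G_F\le K^{-1}$ entrywise,
and the entries of $K^{-1}$ are at most one plus the sum of all resistances.

We write $S$ also for the set of its ports. If $S$ is disjoint from $F$ and
\[A(F,S)=X_S^{-1}+G_F[S,S],\]
the Woodbury formulas read
\begin{align}
\det K_{F\cup S}&=\det K_F\,\det X_S\,\det A(F,S),\label{w1}\\
G_{F\cup S}&=G_F-G_F[\,\cdot\,,S]\,A(F,S)^{-1}\,G_F[S,\cdot\,],\label{w2}\\
A(F,S)^{-1}&=X_S-X_S\,G_{F\cup S}[S,S]\,X_S.\label{w3}
\end{align}
Thus $A(F,S)$ and its inverse have norm $U^{O(1)}$. Eliminating a subset $S'$ from
$A(F,S)$ leaves the Schur complement $A(F\cup S',S\setminus S')$.

The two positivity theorems we need are the following. Let
$a_1,\dots,a_k,b_k,\dots,b_1$ lie in this order on the outer face of a finite plane
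graph. Then $\det(g(a_i,b_j))\ge0$ if $g(a,b)$ is the sum, assumed convergent, over
all walks from $a$ to $b$ of the product of nonnegative weights on directed edges
\cite{Fo}. The same is true if $g(a,b)=\langle\sigma_a\sigma_b\rangle$ for
ferromagnetic couplings and free boundary conditions \cite{Li}.

\head{Lemma 5} Let $\gamma$ and $\gamma'$ be disjoint simple arcs contained in the
curves of the dissection, crossing no edge of $F$. Let $P$ list in order the ports
on one side of $\gamma$, and $P'$ those on one side of $\gamma'$, each list having
at least three terms. Then $G_F[P,P']$ is cylindric with bound $U^{O(1)}$, up to
signs of rows and columns and reversal of their order.

\head{Proof} Delete the edges crossed by the two arcs. By adding edges of weight
zero we can make the graph underlying $K_F$ connected, with $P$ and $P'$ the
boundary cycles of two faces. In the Ising case every component has an even number
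of vertices. By Euler's formula all its faces on the sphere then satisfy Kasteleyn's
condition, and each added edge can be oriented so as to preserve this.

Remove the two faces and lift the graph to the universal cover of the remaining
annulus. We get a periodic graph in a strip, with a matrix $\hat K$. The lifts of
$P$ and $P'$ run along the two sides. Exhaust the strip by finite connected induced
subgraphs $\Omega$ without holes, made of whole cells in the Ising case. Let
$\hat G_\Omega$ be the inverse of the restriction of $\hat K$ to $\Omega$.

In the tree case $\hat G_\Omega$ is a sum over walks times a positive diagonal
matrix. Its entries from one side of the strip to the other form a totally
nonnegative matrix, by Fomin's theorem. Also $\hat G_\Omega$ increases to a
symmetric matrix $\hat G$ with the same row sums as $G_F$.

In the Ising case take ports $p$ and $p'$ on opposite sides. Join them by an edge
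passing around the right end of $\Omega$, oriented according to Kasteleyn's
condition. Differentiating the Pfaffian in the weight of this edge shows that
$\hat G_\Omega(p,p')=\pm\langle\sigma_a\sigma_b\rangle_\Omega$, where the sign is
determined by the orientation of the new edge. Moving $p$ one step along its side
changes the new face by one edge. This changes the sign by a factor depending only
on the orientation of that edge. The same holds for $p'$. So, apart from an overall
sign, the sign is $\eta_p\eta'_{p'}$, where each of $\eta$ and $\eta'$ is periodic
or antiperiodic. The correlations form a totally nonnegative matrix by Lis's
theorem. (If several ports belong to one vertex, attach a leaf to the vertex for
each of them.)

Since all $x_e<1$, the correlations decay exponentially along the strip, uniformly
in $\Omega$. For in the random cluster representation each period has conditional
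probability bounded below of having no open edge. The rate of decay will not matter.
By (\ref{corr}), a subsequence of the $\hat G_\Omega$ converges entrywise to an
exponentially decaying matrix $\hat G$.

In both cases $\hat G$ is a bounded inverse of $\hat K$. So it is periodic and its
symbol is the inverse of the symbol of $\hat K$. Cut the annulus along a simple dual
path joining the two removed faces, and meeting each between its last and first
port. The symbol of $\hat K$ is then $K_F(\theta)$, obtained from $K_F$ by
multiplying the entries on this path by $e^{\pm i\theta}$. For
$|\theta|\le U^{-C}$ the Neumann series gives
\[\|K_F(\theta)^{-1}-G_F\|\le U^{O(1)}|\theta|.\]
Let $\hat A$ consist of the absolute values of the entries of $\hat G$ from one side
to the other. It is periodic and totally nonnegative. Up to signs of rows and
columns, its symbol at $\theta_0+\theta$ is $K_F(\theta)^{-1}[P,P']$. Here
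$\theta_0=\pi$ if $\eta'$ is antiperiodic, and $\theta_0=0$ otherwise. This is the
assertion.\medskip

Consider now a region of the dissection, with the edges of its seam numbered along
the arcs. Let $F$ consist of the crossed edges interior to the children and an
initial part of the seam. Take $m$ ports, made up of $O(1)$ intervals of the
boundary and of the rest of the seam. They lie along $O(1)$ arcs, which we trim so
as to be disjoint. Lemma~5 applies to the block of $G_F$ between two different arcs,
one side of each at a time. For the block between an arc and itself we halve the
arc, apply Lemma~5 between the halves, and repeat. Blocks with at most two rows or
columns are kept as they are.

By Proposition~1 it follows that, given $G_F$ on these ports with error $\delta$, we
can find in $m^2L^{O(1)}$ operations an approximation with error $U^{O(1)}\delta$
which costs $mL^{O(1)}$ to apply. We call this {\it compression}.

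Two difficulties remain. Lemma~5 says nothing about $A(F,S)^{-1}$, because in
(\ref{w3}) the edges of $S$ are present. And each compression magnifies the error,
so we cannot afford a long sequence of them. The first is met by keeping the inverse
in factored form, the second by a Newton step.

\head{Lemma 6} Let $F$ be as above and let $S$ be the next $m$ edges of the seam.
Suppose $A=A(F,S)$ is given with error $\delta\le U^{-C\sqrt{\log n}}$. In
$m^22^{O(\sqrt{\log n})}L^{O(1)}$ operations we can find $\log|\det A|$ with error
$U^{O(\sqrt{\log n})}\delta$, and a matrix $Y$ with
\[\|Y-A^{-1}\|\le U^c\delta\]
which costs $m\,2^{O(\sqrt{\log n})}L^{O(1)}$ to apply. Here $c$ and $C$ are
absolute constants.

\head{Proof} For $m=1$ we compute directly. Otherwise divide $S$ into
$k=\min(m,\lceil2^{\sqrt{\log n}}\rceil)$ nearly equal intervals $S_1,\dots,S_k$.
The recursion will have depth $O(\sqrt{\log n})$.

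Let $A_j$ be the Schur complement left after $S_1,\dots,S_{j-1}$ are eliminated. Let
$D_j$ be its diagonal block at $S_j$, and let $C_j$ and $R_j$ be the parts below and
to the right of $D_j$. Assemble these into a block diagonal matrix $D$, a lower
triangular one $C_*$ and an upper triangular one $R_*$. Then
\begin{equation}A=(D+C_*)\,D^{-1}(D+R_*).\label{LU}\end{equation}
The same formula holds for the leading submatrix $A^{(j)}$ on
$S_1\cup\dots\cup S_j$. By (\ref{w3}) the matrices $A^{(j)}$ and $D_j$ and their
inverses have norm $U^{O(1)}$. Hence so do the factors in (\ref{LU}) and their
inverses.

First compress $A$, getting $\tilde A$. Suppose inductively that $A_1,\dots,A_j$ are
known with error $U^c\delta$. For $i\le j$ we compress $C_i$ and $R_i$, and
recursion gives $Y_i$ approximating $D_i^{-1}$. All of these have error at most
$U^{2c}\delta$. Put them into (\ref{LU}), with $Y_i^{-1}$ in place of $D_i$. The
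product is within $U^{2c+O(1)}\delta$ of $A^{(j)}$, and so its inverse $V$ is within
$U^{2c+O(1)}\delta$ of $N=(A^{(j)})^{-1}$. We can apply $V$ by forward and back
substitution, using each $Y_i$ twice. Set
\[V'=2V-V\tilde A^{(j)}V.\]
Then
\[V'-N=-(V-N)A^{(j)}(V-N)-V(\tilde A^{(j)}-A^{(j)})V.\]
The first term has norm at most $U^{4c+O(1)}\delta^2\le\delta$. So
$\|V'-N\|\le U^{O(1)}\delta$, with an exponent that does not depend on $c$ or $j$.

We compute $A_{j+1}$ one column at a time, as a Schur complement in $\tilde A$,
using $V'$ for the inverse. Its error is again $U^{O(1)}\delta$ with such an
exponent. If $c$ exceeds these exponents the induction continues. At $j=k$ we take
$Y=V'$. Also $\log|\det A|=\sum\log|\det D_j|$. The inputs at depth $d$ of the
recursion have error $U^{cd}\delta$, which is small enough for the argument and
gives the stated error in the determinant.

If $a(m)$ is the cost of applying $Y$, then
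\[a(m)\le4\sum_ja(|S_j|)+km\,L^{O(1)},\]
so $a(m)\le m\,2^{O(\sqrt{\log n})}L^{O(1)}$. Apart from the recursive calls, the
construction takes $O(km)$ applications of this cost and $O(k)$ compressions.
Summing over the recursion gives the bound stated.\medskip

\head{Proposition 2} Let $W\ge2$ and $0<\eps<1/2$. There is a deterministic
algorithm which, for any connected planar graph with $n$ vertices and conductances
$W^{-1}\le c_e\le W$, computes $\log T$ to within $\eps$ in the number of bit
operations (\ref{time}). The same holds for $\log Z$ with couplings $0\le J_e\le W$.

\head{Proof} For each region we compute $G_F$ on the inner ports of its boundary,
where $F$ is the set of crossed edges in its interior. When the boundary edges are
absent $K_F$ is a direct sum, so this matrix does not depend on which edges are
present outside the region. At a leaf we invert a matrix of order $O(\log^2n)$, with
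error $\delta$, and record its determinant.

At any other region the matrices of the children give $A(F,S)$, where now $F$ is the
set of crossed edges interior to the children and $S$ is the seam. We apply Lemma~6,
and then evaluate (\ref{w2}) on the boundary one column at a time, with the outer
factors compressed. This costs $(t+s)^22^{O(\sqrt{\log n})}L^{O(1)}$ and multiplies
the error by $U^{O(1)}$.

By (\ref{w1}), $\log|\det K|$ is the sum of the contributions of the leaves and of
$\log|\det X_S\det A(F,S)|$ over the seams. The total error is
$U^{O(\log n)}\delta$. So we may take $\delta=U^{-C\log n}$, and then
$L=O(\log n\,\log U)$. Lemma~4 now gives (\ref{time}) as a bound for the number of
arithmetic operations.

It remains to account for rounding, which we do in fixed point. An elimination in
Proposition~1 or at a leaf has $L^{O(1)}$ steps, with multipliers at most 1. So
rounding in it amounts to changing its input by at most $2^{L^{O(1)}}$ units in the
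last place. A rounding error in a substitution amounts to a change of the right side
of a triangular system in (\ref{LU}). It is therefore magnified by $U^{O(1)}$,
whatever the number of blocks. Thus each level of either recursion magnifies
rounding errors by at most $2^{L^{O(1)}}$, and $L^{O(1)}$ digits make them
negligible compared with $\delta$.

\head{Remark 1} Proposition~1 also shows that the product of an $m\times m$ totally
nonnegative matrix with any other matrix can be found in $m^2L^{O(1)}$ operations.
This is an analogue of the quadratic time $(\min,+)$ product of Monge matrices. The
error is small in norm, so very small entries are not found to relative accuracy. We
have not tried to reduce the powers of $L$, and make no claim that the algorithms
are practical as they stand.

\head{Remark 2} Proposition~2 does not give the exact integer $T$ any faster than
before, since that requires of order $n$ digits. Nor does it cover couplings of both
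signs, for which the theorem of Lis fails.

\head{Remark 3} The boundary matrices of a planar bipartite dimer model are also
totally nonnegative \cite{P}. But their entries may be exponentially large, so that
$L$ is no longer logarithmic in $n$. One would need a rescaling of the vertices
which keeps all the $G_F$ of moderate size, and we do not know how to find one
quickly. We expect nevertheless that the following is true.

\head{Conjecture} The number of perfect matchings of a planar bipartite graph with
$n$ vertices can be computed with relative error $\eps$ in time
$n^{1+o(1)}\log^{O(1)}(1/\eps)$.

\end{document}
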